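\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\PP}{\mathsf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Jumps of the magnetic density of states]{Jumps of the density of states and flat bands\\ for magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operator with a bounded magnetic field $B$ and a bounded electric potential $V$. In dimension two, for an arbitrary ergodic pair $(B,V)$, we prove that no jump of the integrated density of states exceeds $|\overline B|/2\pi$, where $\overline B$ is the mean field. For every field, some potential attains this bound. Thus the integrated density of states is continuous for all potentials if and only if $\overline B=0$. In dimension three we obtain log-H\"older continuity for every field of constant direction. The proofs apply Jensen's inequality to a finite-rank determinant, after a complex deformation in one direction. Finally, we show that the jumps are not quantized. For a constant field and any planar lattice with more than two flux quanta per cell, we construct small periodic potentials whose lowest band is isolated, exactly flat, and has one state per cell.
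\end{abstract}

\maketitle

\noindent{\it Mathematics classification}: 35J10, 35P20, 47B80, 81Q10.

\noindent{\it Keywords}: Magnetic Schr\"odinger operator, density of states, eigenvalues of infinite multiplicity.

\section{Introduction}

The continuity of the integrated density of states (IDS) of an ergodic Schr\"odinger operator is Problem 14 in Simon's list \cite{Si}. A jump at $E$ means that $E$ is almost surely an eigenvalue of infinite multiplicity. Without magnetic field, jumps have been excluded by complex quasi-momenta for periodic potentials (see Thomas \cite{Th}), by subharmonicity in dimension one (see Craig-Simon \cite{CS}), and by quantitative unique continuation for all bounded potentials in dimensions two and three (see Bourgain-Klein \cite{BK}).
\medskip

With a magnetic field, jumps do occur. In the plane, each Landau level of a constant field $b$ gives a jump $b/2\pi$. Other examples come from the Pauli operator (see Aharonov-Casher \cite{AC}, Dubrovin-Novikov \cite{DN}) and from Laplace transformations (see Novikov-Veselov \cite{NV}). Recently Danilov \cite{Da} found non-constant periodic potentials for which a higher Landau level remains an eigenvalue. On the other hand, continuity is known for periodic operators with zero flux (see Birman-Suslina \cite{BS}) and for generic periodic potentials in a constant field of rational flux (see Klopp \cite{Kl}). It is also known for random models which satisfy a Wegner estimate (see \cite{HLMW1}, \cite{CHK}, and Erd\H os-Hasler \cite{EH} for random fields).

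To our knowledge, the problem has remained open for general ergodic coefficients, even for planar fields of mean zero and for a constant field in dimension three. The method of \cite{BK} needs a unique continuation estimate with rate $\exp(-|x|^\beta)$ where $d<\beta/(\beta-1)$. In a magnetic field the Gaussian eigenfunctions force $\beta\ge2$, which excludes every $d\geq2$.
\medskip

Our first aim is to solve this problem in the plane, by finding the largest possible jump for every bounded ergodic field, and in dimension three for fields of constant direction. The scheme is borrowed from Khochman's count of resonances near an eigenvalue of infinite multiplicity \cite{Kh}, which builds on Bony-Bruneau-Raikov \cite{BBR}. One deforms the operator in a single direction, splits off a part of finite rank, bounds the resulting determinant from above everywhere and from below at one point, and applies Jensen's inequality. Here the deformation is that of Thomas, and the determinant is a function of the deformation parameter instead of the energy. For large imaginary values of this parameter the planar problem is governed by the Pauli operator, as in the periodic case \cite{BS}.

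Our second aim is to decide whether a jump must have the full size $b/2\pi$. It need not: we construct magnetic crystals whose ground band is exactly flat and has smaller density. Fefferman-Shapiro-Weinstein \cite{FSW} (see also \cite{Bu}) showed that a magnetic field can cancel the tunneling between two wells. In our examples it is cancelled between all the sites of a lattice at once.

In Section \ref{secJ} we introduce the deformation and the determinant. The upper bounds are proved in Section \ref{secU}, and the flat bands are constructed in Section \ref{secF}.

\section{Assumptions and results}

In this section, we fix the class of operators and state the theorems. Let $B\in L^\infty(\R^2)$ be real, and let $\phi$ be a real solution of $\Delta\phi=B$. Then $\phi\in W^{2,p}_{\rm loc}$ for all $p<\infty$, so $A=(-\p_2\phi,\p_1\phi)$ is continuous and divergence free. We work in dimension $d=2$ or $3$. For $d=3$ we put $A_3=0$, so that the field is $(0,0,B(x_1,x_2))$. For real $V\in L^\infty(\R^d)$, let
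\[
\Pi_j=-i\p_j-A_j,\qquad H_0=\sum_{j=1}^d\Pi_j^2,\qquad H=H_0+V .
\]
The Dirichlet realizations in $\Lambda_L=\,]-L/2,L/2[^d$ are denoted by $H_{0,L}$ and $H_L$. We fix $M\geq1$ and an energy $E\in\R$ with
\[
|B|\le M,\qquad |V|\le M,\qquad |E|\le M,
\]
and for $0<\ep\le\frac12$ we set
\[
\eta(E,\ep)=\limsup_{L\to\infty}L^{-d}\rank\one_{[E-\ep,E+\ep]}(H_L).
\]
Let $B_R(x)$ be the average of $B$ over the disc of center $x$ and radius $R$, and for $d=2$ let
\[
\beta(R)=\limsup_{L\to\infty}L^{-2}\int_{\Lambda_L}|B_R| .
\]

\begin{thm}\label{T2}\emph{\bf[Upper bound]}
Let $d=2$. There is $C=C(M)$ such that, for all $R\geq1$,
\begin{equation}\label{gen}
\eta(E,\ep)\le\frac{\beta(R)}{2\pi}+CR^{-1/3}+\frac{e^{CR^2}}{|\ln\ep|}.
\end{equation}
If $B$ is a constant $b>0$, then
\begin{equation}\label{const}
\eta(E,\ep)\le\frac b{2\pi}+\frac{C(M,b)}{|\ln\ep|}.
\end{equation}
\end{thm}

Suppose now that $(B,V)$ is a bounded measurable random field, stationary and ergodic under the translations of $\R^2$ or of a lattice. Periodic and almost periodic coefficients are included. Let $\overline B$ be the mean of $B$, averaged over a cell in the lattice case. Almost surely, the eigenvalue counting measures of $H_L$, divided by $L^2$, converge vaguely to a non-random measure $\varrho$. Moreover $\varrho(I)$ is the expected trace per unit area of $\one_I(H)$ (see \cite{Ue}, \cite{DIM}, \cite{HLMW2}). The IDS is the distribution function of $\varrho$.

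\begin{cor}\label{Cor}\emph{\bf[Largest jump]}
For every such pair $(B,V)$ and every $E\in\R$,
\[
\varrho(\{E\})\le|\overline B|/2\pi .
\]
Equality holds for $V=-\operatorname{sign}(\overline B)B$ and $E=0$. In particular, the IDS is continuous for every $V$ if and only if $\overline B=0$.
\end{cor}

\begin{thm}\label{T3}\emph{\bf[Continuity in dimension three]}
Let $d=3$ and $0<\kappa<\frac14$. Then $\eta(E,\ep)\le C(M,\kappa)|\ln\ep|^{-\kappa}$. In particular, the IDS is continuous whenever it exists.
\end{thm}

We return to the plane, and write $|\Gamma|$ for the area of a cell of a lattice $\Gamma$.

\begin{thm}\label{TF}\emph{\bf[Flat ground band]}
Let $d=2$, let $B=b>0$ be constant, and let $\Gamma$ be a lattice with $b|\Gamma|>4\pi$. For every integer $s\geq1$ there are real $\Gamma$-periodic potentials $V\in C^s$, with positive mean and arbitrarily small $C^s$ norm, such that $\inf\sigma(H)=b$, the point $b$ is isolated in $\sigma(H)$, and
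\[
\varrho(\{b\})=1/|\Gamma| .
\]
\end{thm}

\begin{rem}
The flux $b|\Gamma|/2\pi$ may be irrational, so every number in $]0,b/4\pi[$ is a jump. For potentials of one variable, and for the fluxes $1,\frac12,\frac13,\dots$, every eigenvalue is a Landau level shifted by the mean of $V$ (see \cite{Da}). Theorem \ref{TF} shows that this fails for every flux larger than $2$. We do not know whether jumps in $[b/4\pi,b/2\pi[$ occur. Fields of variable direction in dimension three are not treated here.
\end{rem}

\section{Counting eigenvalues via complex deformation}\label{secJ}

In this section, we bound the number of eigenvalues of $H_L$ near $E$ by the dimension of an approximate kernel of a deformed operator. Here and in Section \ref{secU}, constants depend only on $M$ unless stated otherwise, and $\|\cdot\|_2$ is the Hilbert-Schmidt norm. The diamagnetic inequality $|e^{-tH_{0,L}}(x,y)|\le e^{t\Delta}(x,y)$ gives, for $K>0$, measurable $S\subset\Lambda_L$ and $d\le3$,
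\begin{equation}\label{dia}
\rank\one_{[0,K]}(H_{0,L})\le CK^{d/2}L^d,\qquad \|\one_S(H_{0,L}+1)^{-1}\|_2^2\le C|S| .
\end{equation}
Let $j=1$ if $d=2$, and $j=3$ if $d=3$. On the domain of $H_L$ we define
\[
H(z)=H_{0,L}+2z\Pi_j+z^2+V-E,\qquad z\in\C .
\]
For real $t$, the operator $H(t)=e^{-itx_j}(H_L-E)e^{itx_j}$ is unitarily equivalent to $H_L-E$. For $\tau\geq2M$, let $k_L(\tau)$ be the largest dimension of a subspace on which $\|H(i\tau)u\|\le\|u\|$.

\begin{prop}\label{PJ}
The number $k_L(\tau)$ is finite, and
\[
\rank\one_{[E-\ep,E+\ep]}(H_L)\le k_L(\tau)+CL^d\,\frac{\tau^d\ln\tau}{|\ln\ep|}.
\]
\end{prop}

\begin{proof}
Put $K=400\tau^2$, $P=\one_{[0,K]}(H_{0,L})$ and $N=\rank P\le C\tau^dL^d$. The operator $Q_0=H_{0,L}+KP$ satisfies $\|Q_0^{-1}\|\le K^{-1}$ and $\|\Pi_jQ_0^{-1}\|\le K^{-1/2}$. For $|z|\le3\tau$ this gives
\[
\|(2z\Pi_j+z^2+V-E)Q_0^{-1}\|\le\tfrac6{20}+\tfrac{10}{400}<\tfrac12 .
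\]
Hence $Q(z)=H(z)+KP$ has a holomorphic inverse, of norm at most $2/K$. On the $N$-dimensional space $\operatorname{Ran}P$ we consider
\[
F(z)=I-KPQ(z)^{-1},\qquad\|F(z)\|\le3 .
\]

Suppose that $\|H(z)u\|\le\delta\|u\|$ with $\delta\le1$, and let $v=Pu$. From $u=Q^{-1}H(z)u+KQ^{-1}v$ we get $\|u\|\le4\|v\|$ and $F(z)v=PQ^{-1}H(z)u$. Thus $u\mapsto v$ is injective and $\|F(z)v\|\le\delta\|v\|$. It follows that $k:=k_L(\tau)\le N$. It also follows that for real $t$ the matrix $F(t)$ has at least $m:=\rank\one_{[E-\ep,E+\ep]}(H_L)$ singular values not exceeding $\ep$.

Conversely, suppose that $\|F(i\tau)v\|\le\|v\|/2K$, and let $u=KQ(i\tau)^{-1}v$. Then $Pu=v-F(i\tau)v$ and $H(i\tau)u=KF(i\tau)v$, so that $\|H(i\tau)u\|\le\frac12\|v\|\le\|u\|$. Therefore the $N-k$ largest singular values of $F(i\tau)$ exceed $1/2K$.

We may assume $m>k$. By the singular value decomposition, there are isometries $J_1,J_2:\C^{N-k}\to\operatorname{Ran}P$ such that $D(z)=\det(J_1^*F(z)J_2)$ satisfies $|D(i\tau)|\geq(2K)^{-N}$. For any $z$, $|D(z)|$ is at most the product of the $N-k$ largest singular values of $F(z)$. So $|D|\le3^N$ on the half disc $\{|z|\le3\tau,\ \im z\geq0\}$, and $|D|\le3^N\ep^{m-k}$ on its diameter. The harmonic measure of the diameter at $i\tau$ is $1-\frac4\pi\arctan\frac13>\frac12$. The Poisson-Jensen inequality yields
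\[
-N\ln(2K)\le\ln|D(i\tau)|\le N\ln3-\tfrac12(m-k)|\ln\ep| ,
\]
which proves the proposition.
\end{proof}

The next lemma removes the boundary condition and the potential.

\begin{lem}\label{Lcut}
For $L\geq8\tau$ there is a space $\mathcal N\subset H^2(\R^d)$ of functions compactly supported in $\Lambda_L$ such that $\dim\mathcal N\geq k_L(\tau)-C\tau^5L^{d-1}$ and
\begin{equation}\label{near}
\|(H_0+2i\tau\Pi_j-\tau^2)u\|\le C\|u\|,\qquad u\in\mathcal N .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal N_0$ be a space realizing $k_L(\tau)$. For $u\in\mathcal N_0$ we have $\|H_{0,L}u\|\le2\tau\|\Pi u\|+C\tau^2\|u\|$ and $\|\Pi u\|^2\le\|H_{0,L}u\|\|u\|$. Hence $\|H_{0,L}u\|\le C\tau^2\|u\|$ and $\|\Pi u\|\le C\tau\|u\|$.

Let $S$ be the part of $\Lambda_L$ within distance $2\tau$ of the boundary. By (\ref{dia}), the map $u\mapsto\one_Su$ on $\mathcal N_0$ has squared Hilbert-Schmidt norm at most $C\tau^4|S|$. So $\|\one_Su\|\le\frac12\|u\|$ on a subspace $\mathcal N_1$ of codimension at most $C\tau^5L^{d-1}$.

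Take a smooth $0\le\chi\le1$, equal to $1$ on $\Lambda_L\setminus S$ and to $0$ within distance $\tau$ of the boundary, with $|\nabla\chi|+|\Delta\chi|\le C/\tau$. For $u\in\mathcal N_1$ we have $\|\chi u\|\geq\frac12\|u\|$, and $\chi u\in H^2$ by interior regularity. The commutator
\[
[H(i\tau),\chi]u=-2i\nabla\chi\cdot\Pi u-(\Delta\chi)u+2\tau(\p_j\chi)u
\]
has norm at most $C\|u\|$. Since $|V-E|\le2M$, we can take $\mathcal N=\chi\mathcal N_1$.
\end{proof}

\section{Upper bound for the density of states near $E$}\label{secU}

In this section, we estimate $\dim\mathcal N$ and deduce Theorem \ref{T2}, Corollary \ref{Cor} and Theorem \ref{T3}. Let first $d=2$, and let $\p,\bar\p$ be the derivatives with respect to $x_1\pm ix_2$. The operators $a_\pm=\Pi_1\pm i\Pi_2$ satisfy
\begin{equation}\label{apm}
a_+=-2ie^{-\phi}\bar\p e^{\phi},\qquad a_-=-2ie^{\phi}\p e^{-\phi},\qquad a_\mp a_\pm=H_0\mp B .
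\end{equation}
Let $n_L(\mu)$ be the largest dimension of a space of pairs $v=(v_+,v_-)\in H^1(\R^2)^2$, supported in $\Lambda_L$, on which
\begin{equation}\label{pauli}
\|a_+v_+\|^2+\|a_-v_-\|^2\le\mu^2\|v\|^2 .
\end{equation}

\begin{lem}\label{Lred}
There is $C_0=C_0(M)$ such that $\dim\mathcal N\le n_L(C_0/\tau)$.
\end{lem}

\begin{proof}
We have $a_\pm+i\tau=e^{\mp i\tau x_2}a_\pm e^{\pm i\tau x_2}$ and
\[
(a_\pm+i\tau)(a_\mp+i\tau)=H_0+2i\tau\Pi_1-\tau^2\pm B .
\]
For $u\in\mathcal N$ put $v_\pm=e^{\pm i\tau x_2}(a_\mp+i\tau)u$. Then $\|a_\pm v_\pm\|\le C\|u\|$ by (\ref{near}). Since $\Pi_1$ is symmetric,
\[
\|v_+\|+\|v_-\|\geq2\|(\Pi_1+i\tau)u\|\geq2\tau\|u\| .
\]
So $u\mapsto v$ is injective, and (\ref{pauli}) holds with $\mu=C_0/\tau$.
\end{proof}

To estimate $n_L$ we first average the field, and then use magnetic coherent states as in Lieb-Solovej-Yngvason \cite{LSY}.

\begin{lem}\label{LP}
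If $R\geq R_0(M)$ and $\mu\le R^{-1/3}e^{-MR^2/4}$, then
\[
\limsup_{L\to\infty}L^{-2}n_L(\mu)\le\frac{\beta(R)}{2\pi}+CR^{-1/3}.
\]
\end{lem}

\begin{proof}
Let $\phi_R$ and $A_R$ be the averages of $\phi$ and $A$ over discs of radius $R$, and let $a^R_\pm$ be the corresponding operators. The potential $A_R$ is $C^1$, and its field $B_R$ is Lipschitz with constant $C/R$. Since $y\mapsto\frac M4|y-x|^2\pm\phi(y)$ is subharmonic, $\psi=\phi-\phi_R$ satisfies $|\psi|\le MR^2/8$. By (\ref{apm}), the substitution $w_\pm=e^{\pm\psi}v_\pm$ turns (\ref{pauli}) into
\[
\textstyle\sum_\pm\|a^R_\pm w_\pm\|^2\le R^{-2/3}\|w\|^2 .
\]

Put $r=R^{1/3}$ and $g_x(y)=r^{-1}g((y-x)/r)$, where $g$ is real, smooth, supported in the unit disc and normalized in $L^2$. The Poincar\'e gauge centered at $x$ gives a real function $\vartheta_x$ with
\[
A_R(y)=\nabla\vartheta_x(y)+(y-x)^\perp\int_0^1tB_R(x+t(y-x))\,dt .
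\]
Let $a^x_\pm$ correspond to the potential $\nabla\vartheta_x+\frac12B_R(x)(y-x)^\perp$, whose field is constant. On the support of $g_x$ this potential differs from $A_R$ by at most $Cr^2/R=CR^{-1/3}$. As $\int g_x^2\,dx=1$ and $\int|\nabla g_x|^2dx=Cr^{-2}$, we obtain
\[
\int\textstyle\sum_\pm\|a^x_\pm(g_xw_\pm)\|^2\,dx\le CR^{-2/3}\|w\|^2 .
\]
Let $P^x$ be the spectral projection of $a^x_-a^x_+\oplus a^x_+a^x_-$ on $[0,\lambda]$, with $\lambda=R^{-1/3}$. The last inequality implies
\begin{equation}\label{coh}
(1-CR^{-1/3})\|w\|^2\le\int_{\Lambda_{L+2r}}\|P^xg_xw\|^2\,dx .
\end{equation}
If $B_R(x)\neq0$, the direct sum has the Landau levels $2q|B_R(x)|$, each of density $|B_R(x)|/2\pi$. The level $q=0$ occurs once and the others twice. Hence $\|P^xg_x\|_2^2\le(|B_R(x)|+\lambda)/2\pi$, and the same bound holds when $B_R(x)=0$. Summing (\ref{coh}) over an orthonormal family of pairs $w$ gives the lemma.
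\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Proposition \ref{PJ} and Lemmas \ref{Lcut} and \ref{Lred} give, for every fixed $\tau\geq2M$,
\begin{equation}\label{main}
\eta(E,\ep)\le\limsup_{L\to\infty}L^{-2}n_L(C_0/\tau)+C\frac{\tau^2\ln\tau}{|\ln\ep|}.
\end{equation}
For $R\geq R_0$, we get (\ref{gen}) from Lemma \ref{LP} with $\tau=(C_0+2M)R^{1/3}e^{MR^2/4}$. For $R<R_0$ it follows from (\ref{dia}).

If $B=b$, we fix $\tau$ such that $\mu=C_0/\tau$ satisfies $\mu^2\le b$. Let $p_0$ be the projection onto the lowest Landau level, and $T=\one_{\Lambda_L}p_0\one_{\Lambda_L}$. The left side of (\ref{pauli}) is at least $2b(\|v\|^2-\|p_0v_+\|^2)$, so $\langle Tv_+,v_+\rangle\geq\frac12\|v\|^2$. Since $t+2t(1-t)\geq1$ on $[\frac12,1]$,
\[
n_L(\mu)\le\rank\one_{[1/2,1]}(T)\le\tr T+2\tr(T-T^2).
\]
Here $\tr T=bL^2/2\pi$, while $\tr(T-T^2)=\int_{\Lambda_L}\int_{\R^2\setminus\Lambda_L}|p_0(x,y)|^2=O(L)$ by the Gaussian decay of the kernel. Now (\ref{const}) follows from (\ref{main}).
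\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By vague convergence, $\varrho(\{E\})\le\eta(E,\ep)$ almost surely. By the pointwise ergodic theorem, $\beta(R)$ is almost surely the mean of $|B_R|$, for all integers $R$. By the mean ergodic theorem, this mean tends to $|\overline B|$. The inequality follows by letting $\ep\to0$ and then $R\to\infty$ in (\ref{gen}).

The case of equality is the Aharonov-Casher count. Let for instance $\overline B>0$ and $V=-B$, so that $H=a_-a_+\geq0$. Change $B$ by a bounded amount within distance $1$ of $\p\Lambda_L$, so that its flux through $\Lambda_L$ is $2\pi n$ with an integer $n=\overline BL^2/2\pi+o(L^2)$. On the torus obtained from $\Lambda_L$, the new field is a constant plus $\Delta\psi$ with $\psi$ periodic. So the kernel of $a_+$ on this torus is $e^{-\psi}$ times the lowest Landau level, and has dimension $n$ (see \cite{DN}).

On each unit disc, an element $u$ of this kernel has modulus comparable to that of a holomorphic function. Hence $\|u\|_\infty\le C\|u\|$, and $u\mapsto\one_Su$ has squared Hilbert-Schmidt norm at most $C|S|$. The cut-off of Lemma \ref{Lcut} and a change of gauge then give a space of Dirichlet test functions, of dimension $n-O(\tau L)$, on which $\|a_+u\|\le C\tau^{-1}\|u\|$. Thus $\varrho([0,C\tau^{-2}])\geq\overline B/2\pi$, and we let $\tau\to\infty$.
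\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\lambda_n$ be the eigenvalues of the planar Dirichlet operator $\Pi_1^2+\Pi_2^2$. With Dirichlet conditions in $(x_1,x_2)$ and periodic conditions in $x_3$, the operator in (\ref{near}) is normal, with eigenvalues $\lambda_n+(\xi+i\tau)^2$, $\xi\in\frac{2\pi}L\mathbb Z$. Its domain contains $\mathcal N$. So $\dim\mathcal N$ is at most the number of these eigenvalues of modulus at most $C$. Each of them has $|\xi|\le C/\tau$ and $|\lambda_n-\tau^2|\le C$.

Fix $T\geq2M$. By (\ref{dia}) in dimension two, averaging over $\tau^2\in[T^2,4T^2]$ gives some $\tau\in[T,2T]$ for which $|\lambda_n-\tau^2|\le C$ holds for at most $CL^2$ indices. For this $\tau$, we have $\dim\mathcal N\le CL^2(1+L/T)$. By Proposition \ref{PJ} and Lemma \ref{Lcut},
\[
\eta(E,\ep)\le\frac CT+C\frac{T^3\ln T}{|\ln\ep|}.
\]
We take $T=2M+|\ln\ep|^\kappa$.
\end{proof}

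\section{Periodic potentials and flat bands}\label{secF}

In this section, we prove Theorem \ref{TF}. Constants now depend on $\Gamma$ and $s$. We write $z=x_1+ix_2$ and $\jb z=(1+|z|^2)^{1/2}$, and integrals over $\C$ are taken with respect to area. After a dilation, $b=2$ and $\phi=|z|^2/2$, and the hypothesis reads
\[
\theta:=\pi/|\Gamma|<\tfrac12 .
\]
For $V=4W$ and $u=fe^{-|z|^2/2}$, formula (\ref{apm}) gives
\begin{equation}\label{conj}
(H-2)u=4e^{-|z|^2/2}(\mathcal L+W)f,\qquad\mathcal L=(\bar z-\p)\bar\p .
\end{equation}
We look for a real periodic $W$ such that $(\mathcal L+W)f=0$ has a solution of polynomial growth. The magnetic translates of $u$ will then span the band.

Let $e_\xi(z)=e^{\bar\xi z-\xi\bar z}$ and $T_\xi g=e_\xi\,g(\cdot-\xi)$. For continuous $g$ of polynomial growth, we define
\begin{align*}
\PP g(z)&=\frac2\pi\int e^{-|y|^2}e_{-y}(z)g(z-y)\,dy=\frac2\pi\int e^{2z\bar w-|z|^2-|w|^2}g(w)\,dw,\\
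Gg(z)&=-\frac1\pi\int\frac{e^{-|y|^2}}{\bar y}\,e_{-y}(z)g(z-y)\,dy .
\end{align*}
The operator $\PP$ is the projection onto the functions $he^{-|z|^2}$ with $h$ entire. We have
\begin{equation}\label{PG}
(z+\bar\p)\PP=0,\qquad\PP(\bar z-\p)=0,\qquad(\bar z-\p)G=I-\PP .
\end{equation}
The last identity holds because $\bar z-\p$ commutes with every $T_\xi$ and maps $-e^{-|z|^2}/\pi\bar z$ to $\delta_0-\frac2\pi e^{-|z|^2}$.

Let $\Gamma^*$ be the lattice of those $\xi$ for which $e_\xi$ is $\Gamma$-periodic. We use the Banach spaces
\[
\mathcal A=\Big\{W=\sum_{\xi\in\Gamma^*}c_\xi e_\xi;\ \sum\jb\xi^s|c_\xi|<\infty\Big\}\subset C^s,\qquad
\mathcal F=\Big\{r=\PP r;\ \int\jb z^s|r|<\infty\Big\}.
\]
We also use weighted versions $X^m_\alpha$ of Sj\"ostrand's algebra \cite{Sj}, for $\alpha\in\R$ and integers $m\geq0$, with norms
\[
\|g\|_{\alpha,m}=\int\jb\xi^m\sup_z\jb z^\alpha\Big|\int g(w)\overline{e_\xi(w)}e^{-|w-z|^2}dw\Big|\,d\xi .
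\]
These are Banach spaces, and replacing the Gaussian by another non-zero Schwartz window gives an equivalent norm (see \cite[Section 11.3]{Gr}). They have the following properties.
\begin{itemize}
\item[(a)] $|g(z)|\le C\jb z^{-\alpha}\|g\|_{\alpha,0}$, by Fourier inversion.
\item[(b)] $\|gh\|_{\alpha+\alpha',m}\le C\|g\|_{\alpha,m}\|h\|_{\alpha',m}$, by the convolution theorem with the squared window.
\item[(c)] $\|\nabla g\|_{\alpha,m}\le C\|g\|_{\alpha,m+1}\le C'(\|g\|_{\alpha,m}+\|\bar\p g\|_{\alpha,m})$, by integration by parts.
\item[(d)] $\|e_\xi\,g(\cdot-y)\|_{\alpha,m}\le C\jb\xi^m\jb y^{|\alpha|}\|g\|_{\alpha,m}$, by a change of variables.
\item[(e)] $\|g\|_{\alpha,m}\le C\sum_{n\le m+3}\sup\jb z^\alpha|\nabla^ng|$, by integration by parts.
\item[(f)] $\int\jb z^{m+\alpha}|\PP g|\le C\|g\|_{\alpha,m}$, by taking $z=\xi$ in the norm.
\end{itemize}
In particular $\mathcal A\subset X^s_0$, and $\PP:X^s_0\to\mathcal F$ is bounded.

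Fix an even Schwartz function $\chi$ such that $\xi\mapsto\int\chi e_\xi$ has compact support, equals $1$ near $0$ and vanishes on $\Gamma^*\setminus\{0\}$. Let $Y$ be the space with norm $\|g\|_{-1/2,s}+\sup\jb z^{1/2}|\chi*g|$. It contains $X^s_{1/2}$.

\begin{lem}\label{LR}
There is a bounded operator $\mathcal R:Y\to X^s_{1/2}$, preserving even functions, such that $\mathcal L\mathcal R=I-\PP$.
\end{lem}

\begin{proof}
Let $\|g\|_Y\le1$ and $h=Gg$. By (d), $h$ and $\PP g$ are bounded in $X^s_{-1/2}$. By (\ref{PG}),
\[
\bar zh=\p h+g-\PP g,\qquad z\PP g=-\bar\p\PP g .
\]
Writing $1=\jb z^{-2}+z\bar z\jb z^{-2}$ and using (b), (c) and (e), we see that $h$ and $\PP g$ are bounded in $X^{s-1}_{1/2}$. Put $\mathcal E=\frac1{\pi z}-\frac1{\pi z}*\chi$ and
\[
\mathcal Rg=\mathcal E*h+\frac1{\pi z}*(\chi*h).
\]
The function $\mathcal E$ is locally integrable, and it decays rapidly because its Fourier transform is a smooth symbol. Hence $\mathcal E*h$ and $\bar\p(\mathcal E*h)=h-\chi*h$ are bounded in $X^{s-1}_{1/2}$. By (c), $\mathcal E*h$ is bounded in $X^s_{1/2}$.

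For the second term, (a) gives
\[
\bar z\,(\chi*h)=(\p\chi+\bar z\chi)*h+\chi*g-\chi*\PP g=O(\jb z^{-1/2}).
\]
So $\chi*h=O(\jb z^{-3/2})$. Its derivatives obey the same bound, since its Fourier transform has compact support. Its convolution with $1/\pi z$ is therefore $O(\jb z^{-1/2})$ together with all derivatives, and (e) applies. Finally $\bar\p\mathcal Rg=Gg$, so $\mathcal L\mathcal R=I-\PP$. The parity is clear from the formulas.
\end{proof}

The mean of $W$ changes the growth of the solution. To account for this we put $f_\nu=(1+|z|^2)^{-\nu}$ and $q_\nu(z,y)=f_\nu(z-y)/f_\nu(z)$.

\begin{lem}\label{LPhi}
For $W$ near $0$ in $\mathcal A$, with mean $\nu$, there is $\varphi\in X^s_0$, holomorphic in $W$ and zero for $W=0$, such that $f=f_\nu(1+\varphi)$ satisfies
\[
(\mathcal L+W)f=r,\qquad\text{where }r=\PP(Wf).
\]
The map $\Phi(W)=\PP(r/f_\nu)$ is holomorphic with values in $\mathcal F$, and $\Phi(W)=\PP W+O(\|W\|^2)$. If $W$ is even, so are $f$ and $\Phi(W)$.
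\end{lem}

\begin{proof}
For complex $|\nu|<\frac14$ we have $|\nabla^nf_\nu|\le C_n\jb z^{1/2-n}$ and $|\nabla_z^nq_\nu|\le C_n\jb y$. By Cauchy's inequalities, these functions are holomorphic in $\nu$ for the corresponding weighted norms. Consider
\[
g:=(\mathcal L+W)f_\nu=(\nu f_{\nu+1}-\p\bar\p f_\nu)+(W-\nu)f_\nu .
\]
The first term lies in $X^s_{1/2}$ and the second in $X^s_{-1/2}$. Since $\chi*(W-\nu)=0$,
\[
\chi*((W-\nu)f_\nu)(z)=\int\chi(y)(W(z-y)-\nu)(f_\nu(z-y)-f_\nu(z))\,dy=O(\|W\|\jb z^{-1/2}).
\]
So $g\in Y$ is holomorphic in $W$ and vanishes for $W=0$. For small $W$, a Neumann series solves $\psi=-\mathcal R(g+W\psi)$ in $X^s_{1/2}$. Put $f=f_\nu+\psi$ and $\varphi=f_{-\nu}\psi$. Since $\PP\mathcal L=0$,
\[
(\mathcal L+W)f=\PP(g+W\psi)=\PP(Wf).
\]
The operator $\PP_\nu=f_{-\nu}\PP f_\nu$ is obtained by inserting $q_\nu(z,y)$ in the first formula for $\PP$. By (b), (d) and (e), it is bounded on $X^s_0$ and holomorphic in $\nu$. The assertions on $\Phi$ follow from $\Phi(W)=\PP\PP_\nu(W(1+\varphi))$.
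\end{proof}

We now study the linearization $W\mapsto\PP W$. Let $\sigma$ be the Weierstrass sigma function of $\Gamma$, multiplied by the factor $e^{az^2}$ which makes $|\sigma(z)|^2e^{-\theta|z|^2}$ periodic (see \cite{GL}). It is odd, $\sigma'(0)=1$, and its zeros are simple and are the points of $\Gamma$. Put
\[
\ell(z)=\frac{\sigma(2z)}{2z},\qquad\omega=\ell e^{-|z|^2},\qquad\mathcal Ig=\sum_{\mu\in\Gamma/2}g(\mu)T_\mu\omega .
\]
Then $|\omega|\le Ce^{-(1-2\theta)|z|^2}$, and $\mathcal Ig=g$ on $\Gamma/2$. For $r\in\mathcal F$, the identity $r=\PP r$ gives $\sum\jb\mu^s|r(\mu)|\le C\|r\|$. Hence $r\mapsto\mathcal I(\re r)$ and $r\mapsto\mathcal I(\im r)$ are bounded on $\mathcal F$.

In the next lemma, $\omega$ serves as the dual window of a Gaussian Gabor frame, as in Gr\"ochenig-Lyubarskii \cite{GL}. The potential $W_0$ is chosen so that its Toeplitz operator reproduces the lattice Hamiltonian of Kapit-Mueller \cite{KM}. For bounded $g$ we use the entire function
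\[
\tilde g(z,z')=\frac1\pi\int g(w)e^{-(z-w)(z'-\bar w)}dw,
\]
and for entire $h$ we write $h^*(z)=\overline{h(\bar z)}$.

\begin{lem}\label{Llin}
\emph{(i)} There is a real even $W_0\in\mathcal A$, of positive mean, such that
\[
\widetilde W_0(z,z')=\sigma(z)\sigma^*(z')e^{-\theta zz'},\qquad\PP W_0=0 .
\]
\emph{(ii)} There is a bounded real-linear map $\mathcal J$, from the even elements of $\mathcal F$ to the real even elements of $\mathcal A$, such that $\PP\mathcal Jr=r-i\,\mathcal I(\im r)$.

\noindent\emph{(iii)} If $W\in\mathcal A$ is real and even, then $\PP W$ is real on $\Gamma/2$.
\end{lem}

\begin{proof}
Direct computation gives
\begin{equation}\label{heat}
\tilde e_\xi=e^{-|\xi|^2+\bar\xi z-\xi z'},\qquad\PP g(z)=2e^{-|z|^2}\tilde g(2z,0),\qquad\overline{\PP\bar g(z)}=2e^{-|z|^2}\tilde g(0,2\bar z).
\end{equation}

(i) Let $\Theta_0(z,z')=\sigma(z)\sigma^*(z')e^{-\theta zz'}$, and write $\Theta_0(z,\bar z)=\sum c_\xi e_\xi(z)$. The periodic function $z\mapsto\Theta_0(z+y,\bar z-\bar y)$ is bounded by $Ce^{2\theta|y|^2}$ and has Fourier coefficients $c_\xi e^{\bar\xi y+\xi\bar y}$. Taking $y=\xi/2\theta$ gives $|c_\xi|\le Ce^{-|\xi|^2/2\theta}$. Since $2\theta<1$, the function $W_0=\sum e^{|\xi|^2}c_\xi e_\xi$ belongs to $\mathcal A$. It is real and even, and its mean is $c_0>0$. By (\ref{heat}), $\widetilde W_0=\Theta_0$, and $\PP W_0=0$ because $\sigma(0)=0$.

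(ii) For $r=he^{-|z|^2}\in\mathcal F$, let
\[
\Theta(z,z')=\frac12\sum_{\gamma\in\Gamma}h\Big(\frac{z-\gamma}2\Big)\,\ell^*\Big(\frac{z'-\bar\gamma}2\Big)\,e^{-(z-\gamma)(z'-\bar\gamma)/2}.
\]
The series converges locally uniformly, because $r$ is bounded and $2\theta<1$. The function $\Theta(z,\bar z)$ is periodic, and its coefficient at $e_\xi$ is
\[
\frac2{|\Gamma|}\int h(z)\overline{\ell(z)}e^{-2|z|^2-2\bar\xi z+2\xi\bar z}dz=\frac2{|\Gamma|}e^{-|\xi|^2}\langle r,T_\xi\omega\rangle .
\]
For $h=e^{2\bar wz}$ this equality is the reproducing formula, and the general case follows from $r=\PP r$. We define
\[
Jr=\frac2{|\Gamma|}\sum_{\xi\in\Gamma^*}\langle r,T_\xi\omega\rangle e_\xi .
\]
By the decay of $\omega$, $J:\mathcal F\to\mathcal A$ is bounded. Both $J$ and $\mathcal I$ preserve even functions. By (\ref{heat}), $\widetilde{Jr}=\Theta$ on $\{z'=\bar z\}$, hence everywhere.

At $z'=0$ only the term $\gamma=0$ survives, so (\ref{heat}) gives $\PP Jr=r$. At $z=0$ it gives $\PP\overline{Jr}=\sum_{\mu\in\Gamma/2}\overline{r(-\mu)}\,T_\mu\omega$. Thus $\PP(2\re Jr)=r+\mathcal I\bar r$ for even $r$, and we can take
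\[
\mathcal Jr=2\re J\big(r-\tfrac12\mathcal I(\re r)\big).
\]

(iii) For $\mu\in\Gamma/2$ we have $W(\mu-y)=W(\mu+y)$. So the change $y\to-y$ turns the integral defining $\PP W(\mu)$ into its conjugate.
\end{proof}

By (iii), the linearization is not onto when $W$ is real. The symmetry of $H$ supplies the missing equations.

\begin{prop}\label{Pex}
For small $t>0$ there is a real even $W=tW_0+O(t^2)$ in $\mathcal A$ such that the function $f$ of Lemma \ref{LPhi} satisfies $(\mathcal L+W)f=0$.
\end{prop}

\begin{proof}
The map $\Psi(W)=\Phi(W)-\PP W$ is holomorphic and $O(\|W\|^2)$, so it has Lipschitz constant $O(t)$ on a ball of radius $O(t)$. By the contraction principle,
\[
W=tW_0-\mathcal J\Psi(W)
\]
has a real even solution $W=tW_0+O(t^2)$. Applying $\PP$ and using the three parts of Lemma \ref{Llin}, we find that $\Phi=\Phi(W)$ satisfies
\begin{equation}\label{rest}
\Phi=i\,\mathcal I(\im\Psi(W))=i\,\mathcal I(\im\Phi).
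\end{equation}

It remains to show that $r_1=r/f_\nu$ vanishes. Since $Wf\in X^s_{2\nu}$, property (f) gives $r_1\in L^1$. Let $\Omega=e^{-|\cdot|^2/2}*|r_1|$. We have $|q_\nu-1|\le Ct\jb y$ and $|\varphi|\le Ct$. From $r_1=\PP_\nu r_1$ and $\Phi=\PP r_1$ we get
\begin{equation}\label{e1}
|r_1-\Phi|\le Ct\,\Omega .
\end{equation}

The function $u=fe^{-|z|^2/2}$ is even, and by (\ref{conj}) it lies in the domain of $H$. The magnetic translations $U_\gamma u=e_{\gamma/2}\,u(\cdot-\gamma)$, $\gamma\in\Gamma$, commute with $H$, and $U_\gamma^*=U_{-\gamma}$. The reflection $z\to-z$ also commutes with $H$, and exchanges $U_\gamma$ and $U_{-\gamma}$. Therefore, for $\mu\in\Gamma/2$, the number
\[
\langle(H-2)u,U_{2\mu}u\rangle=4e^{-|\mu|^2}\int e^{-|y|^2}e_{-y}(\mu)\,r(\mu-y)\overline{f(\mu+y)}\,dy
\]
is real. In this integral,
\[
r(\mu-y)\overline{f(\mu+y)}=f_\nu(\mu)^2\,r_1(\mu-y)\big(1+O(t\jb y^2)\big),
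\]
uniformly in $\mu$. Since $f_\nu(\mu)>0$, it follows that $|\im\Phi(\mu)|\le Ct\,\Omega(\mu)$. Together with (\ref{rest}) and (\ref{e1}), this gives
\[
\|r_1\|_{L^1}\le Ct\sum_{\mu\in\Gamma/2}\Omega(\mu)+Ct\|\Omega\|_{L^1}\le Ct\|r_1\|_{L^1}.
\]
So $r_1=0$ for small $t$.
\end{proof}

Let $u_0=e^{-|z|^2/2}$, and let $\mathcal K_0$ be the closed span of the $U_\gamma u_0$, $\gamma\in\Gamma$.

\begin{lem}\label{Lgap}
Let $V=4W$ with $W$ as in Proposition \ref{Pex}. There is $c>0$ such that, for small $t>0$ and all $v\perp\mathcal K_0$ in the domain of $H$,
\[
\langle(H-2)v,v\rangle\geq ct\|v\|^2 .
\]
\end{lem}

\begin{proof}
Let $F_a$ be the Fock space with reproducing kernel $e^{az\bar w}$. We identify $F_1$ with $\operatorname{Ran}p_0$. The orthogonal complement of $\mathcal K_0$ in $F_1$ consists of the functions which vanish on $\Gamma$. By Lemma \ref{Llin} (i), the Toeplitz operator $p_0W_0p_0$ has kernel
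\[
e^{z\bar w}\widetilde W_0(z,\bar w)=\sigma(z)\overline{\sigma(w)}e^{(1-\theta)z\bar w}.
\]
So it equals $M_\sigma M_\sigma^*$, where $M_\sigma:F_{1-\theta}\to F_1$ is the bounded operator of multiplication by $\sigma$.

Suppose that $g\in F_1$ vanishes on $\Gamma$, and let $h=g/\sigma$. Outside small discs centered on $\Gamma$ we have $|h|^2e^{-(1-\theta)|z|^2}\le C|g|^2e^{-|z|^2}$. The integral of the left side over the disc at $\gamma$ is controlled by its integral over a surrounding annulus, by subharmonicity of $|he^{-(1-\theta)\bar\gamma z}|^2$. Hence $h\in F_{1-\theta}$. Thus $M_\sigma$ maps onto $F_1\ominus\mathcal K_0$, and $p_0W_0p_0\geq c_1>0$ on this subspace.

Now let $v_0=p_0v$ and $v_1=v-v_0$. Then $v_0\perp\mathcal K_0$, and $H_0-2\geq4(I-p_0)$ gives
\[
\langle(H-2)v,v\rangle\geq(4-Ct)\|v_1\|^2+4c_1t\|v_0\|^2-Ct\|v_0\|\|v_1\|-Ct^2\|v\|^2 .
\]
This implies the lemma.
\end{proof}

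\begin{proof}[Proof of Theorem \ref{TF}]
Take $V=4W$ and $u=fe^{-|z|^2/2}$ from Proposition \ref{Pex}. For small $t$, the potential is small in $C^s$ and has positive mean. Define $Z,Z_0:\ell^2(\Gamma)\to L^2$ by
\[
Z\alpha=\sum\alpha_\gamma U_\gamma u,\qquad Z_0\alpha=\sum\alpha_\gamma U_\gamma u_0 .
\]
The magnetic translates of $(\pi z)^{-1}\sigma(z)u_0$ have Gaussian decay and are biorthogonal to the $U_\gamma u_0$. Hence $Z_0$ is bounded below. Since $|u-u_0|\le Ct\jb ze^{-|z|^2/2}$, we have $\|Z-Z_0\|=O(t)$. So $Z$ is bounded below and $Z_0^*Z$ is invertible. Consequently $\mathcal K=\operatorname{Ran}Z$ is closed and $L^2=\mathcal K+\mathcal K_0^\perp$. Moreover $\mathcal K\subset\ker(H-2)$.

Let $g\perp\mathcal K$ be in the domain of $H$, and write $g=k+v$ with $k\in\mathcal K$ and $v\perp\mathcal K_0$. Then $\|v\|\geq\|g\|$, and Lemma \ref{Lgap} gives
\[
\langle(H-2)g,g\rangle=\langle(H-2)v,v\rangle\geq ct\|g\|^2 .
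\]
Thus $\ker(H-2)=\mathcal K$, and the rest of the spectrum lies in $[2+ct,+\infty[$.

Finally, $ZZ^*$ is invertible on $\mathcal K$ and commutes with the $U_\gamma$. So the magnetic translates of $u_1=(ZZ^*)^{-1/2}u$ form an orthonormal basis of $\mathcal K$. The trace of the eigenprojection over one cell is therefore $\|u_1\|^2=1$, that is, $\varrho(\{2\})=1/|\Gamma|$.
\end{proof}

\end{document}
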